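\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand\dem{\noindent\textbf{Proof: }}
\newcommand\Def{\medskip\noindent\textbf{Definition: }}
\newcommand\rem{\medskip\noindent\textbf{Remark: }}
\newcommand\step[1]{\medskip\noindent$\bullet$ \textit{#1:}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\cG{\mathcal{G}}
\newcommand\cL{\mathcal{L}}
\newcommand\cV{\mathcal{V}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\res{\mathrm{res}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}

\title{The critical regularity for almost reducibility of quasi-periodic cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

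\begin{document}
\maketitle

\textbf{Abstract:} We attach a number $h$ to every real reductive linear group $G$. It equals $2$ for $SL(2,\R)$, $n$ for $GL(n)$, $2n$ for $Sp(2n,\R)$ and $1$ for compact groups. For a diophantine frequency $\omega\in\R^d$ of exponent $\tau$, we prove that $G$-valued cocycles which are $C^k$-close to a constant are almost reducible as soon as $k>h\tau$. If the Lie algebra is not abelian, this is false for $k<h(d-1)$, so the critical regularity is exactly $h(d-1)$ for almost every frequency. For $SL(2,\R)$ we also obtain reducibility when $k>\max(2\tau,\sigma)$ and the fibered rotation number is diophantine of exponent $\sigma$, and when $k>3\tau$ and it is rational with respect to $\omega$.

\section{Introduction}

Let $G$ be a closed subgroup of $GL(n,\R)$ which is stable under transposition, and let $\cG$ be its Lie algebra. Complex groups are included by identifying $\C^n$ with $\R^{2n}$. A rationally independent vector $\omega\in\R^d$ and a continuous map $M:\T^d\to\cG$ define a \textit{quasi-periodic cocycle} $X$ through
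$$\frac{d}{dt}X^t(\theta)=M(\theta+t\omega)X^t(\theta),\qquad X^0(\theta)=Id.$$
A change of variables $Z:q\T^d=\R^d/q\Z^d\to G$ replaces $M$ by
$$Z^*M=Z^{-1}MZ-Z^{-1}\partial_\omega Z,$$
where $\partial_\omega$ is the derivative along $\omega$. One calls $M$ \textit{reducible} if some $Z^*M$ is constant. One calls it \textit{almost reducible in $C^s$} if there are changes of variables $Z_j$ of class $C^s$ and a bounded sequence of constants $A_j\in\cG$ such that $Z_j^*M-A_j\to0$ in $C^s$.

\bigskip
\noindent We study the perturbative case, where $M=A+F$ with $A$ constant and $F$ small, and $\omega$ is diophantine of exponent $\tau$. For analytic $F$, almost reducibility is due to Eliasson \cite{E92,E01}, and in a stronger form, covering the Gevrey class and the symplectic group, to Chavaudret \cite{C2}. For $C^\infty$ cocycles in compact groups it is due to Krikorian \cite{Kr}; see also \cite{Ka}, and \cite{CCE} for the passage from complex to real conjugations. For $F\in C^k$ the following is known.
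\begin{itemize}
\item Chavaudret \cite{C} treats $SL(2,\R)$, $SL(2,\C)$, $O(2)$, $GL(n,\C)$ and $U(n)$. Her main theorem states that for $k\geq k_0$ the map $A+F$ is conjugated to a $C^{k-D}$-limit of reducible maps, with unspecified $k_0$ and $D$. In $SL(2,\R)$ she deduces reducibility when the rotation number is diophantine or rational. She leaves the higher-dimensional symplectic case as an open problem.
\item For discrete-time $SL(2,\R)$ cocycles and large $k$, Cai, Chavaudret, You and Zhou \cite{CCYZ} prove quantitative almost reducibility in $C^s$ for $s\leq k/6$. Cai \cite{Cai} extends it to $s\leq k-2\tau-2$.
\item In the same setting, for a diophantine or rational rotation number, Cai, Lv and Wang \cite{CLW} improve on \cite{CG} and obtain reducibility for $k>14\tau+2$, in $C^s$ for $s<k-10\tau-3$. Recent refinements and applications are in \cite{CLSW,CGH}.
\end{itemize}
In other directions, \cite{AF} treats one-frequency reducibility to rotations in finite regularity, and \cite{WY} treats rough perturbations with a special Fourier structure.

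\bigskip
\noindent The purpose of this paper is to find how many derivatives are really needed. The answer depends on the nilpotent elements of $\cG$. Define $h=h(\cG)\geq1$ by requiring that $2h-1$ be the least positive integer such that
$$(\ad E)^{2h-1}=0\ \text{ on }\cG\quad\text{for every nilpotent matrix }E\in\cG.$$
Thus $h=1$ for compact groups, $h=n$ for $GL(n)$ and $SL(n)$ over $\R$ or $\C$, and $h=2n$ for $Sp(2n,\R)$. Orders of differentiability may be real numbers, in the sense of H\"older.

\begin{thm}\label{main}
Let $k_0>h\tau$ and $A\in\cG$. There exists $\epsilon_0>0$ such that, if $k_0\leq k\leq\infty$, $F\in C^k(\T^d,\cG)$ and $\|F\|_{k_0}\leq\epsilon_0$, then:
\begin{enumerate}
\item $A+F$ is almost reducible in $C^s$ for every $s<k-(h-1)\tau$, by a single sequence $Z_j\in C^\infty(q\T^d,G)$;
\item if $k$ is an integer or $\infty$, then $A+F$ is a limit in $C^k(\T^d,\cG)$ of smooth maps, each reducible by an element of $C^\infty(q\T^d,G)$.
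\end{enumerate}
The integer $q$ depends only on $G$. One can take $q=1$ for $GL(n,\C)$ and $U(n)$, and $q=2$ for $GL(n,\R)$, $SL(n,\R)$, $Sp(2n,\R)$, $O(n)$ and $SL(2,\C)$.
\end{thm}

\noindent The second assertion is the main theorem of \cite{C} with $D=0$, with any $k_0>h\tau$, with a smallness condition independent of $k$, and for all the groups considered here. In particular it settles the symplectic case. The factor $h$ cannot be lowered:

\begin{thm}\label{sharp}
Suppose that $\cG$ is not abelian and $d\geq2$. Let $\omega$ be any rationally independent vector. There exist $A\in\cG$ and a sequence $F_l\in C^\infty(\T^d,\cG)$, tending to $0$ in $C^k$ for every $k<h(d-1)$, such that no $A+F_l$ is almost reducible in $C^1$. If $h>1$, none is almost reducible in $C^0$.
\end{thm}

\noindent Almost every $\omega$ is diophantine of every exponent $\tau>d-1$. For these frequencies the critical regularity is therefore exactly $h(d-1)$. For example, it is $C^2$ for $SL(2,\R)$ and $d=2$.

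\bigskip
\noindent In $SL(2,\R)$, the same scheme gives Eliasson's reducibility theorem in low regularity. Here $\rho$ denotes the fibered rotation number.

\begin{thm}\label{red}
Let $k_0>2\tau$ and $A\in sl(2,\R)$. There exists $\epsilon_0>0$ with the following property. Let $k_0\leq k\leq\infty$, $F\in C^k(\T^d,sl(2,\R))$, $\|F\|_{k_0}\leq\epsilon_0$ and $\rho=\rho(A+F)$.
\begin{enumerate}
\item Suppose that for some $\kappa'>0$ and $\tau\leq\sigma<k$,
\begin{equation}\label{dcrho}
|\rho-\pi\la m,\omega\ra|\geq\kappa'(1+|m|)^{-\sigma}\quad\text{for all }m\in\Z^d.
\end{equation}
Then $A+F$ is reducible by a map which belongs to $C^s(2\T^d,SL(2,\R))$ for every $s<k-\sigma$.
\item If $\rho\in\pi\la\Z^d,\omega\ra$ and $k>3\tau$, the same holds for every $s<k-3\tau$.
\end{enumerate}
\end{thm}

\noindent The almost reducibility and reducibility statements carry over to discrete time with the same exponents (see the remark ending Section \ref{AR}). So the threshold $14\tau+2$ quoted above becomes $2\tau$ when $\sigma=\tau$, and $3\tau$ in the rational case. Up to an arbitrarily small amount, the loss $10\tau+3$ becomes $\tau$ and $3\tau$ respectively, and the loss $2\tau+2$ in almost reducibility becomes $\tau$. We do not claim that these losses are optimal, and we do not decide what happens for $h(d-1)\leq k_0\leq h\tau$.

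\bigskip
\noindent The exponent $h\tau$ arises as follows. At frequency $N$ the small divisors have size $\delta=N^{-\tau}$. We keep the constant part within $\delta$ of a normal matrix, so that the linearized equation costs only $\delta^{-1}$. This requires constant conjugations, which altogether enlarge the perturbation by about $\delta^{-(h-1)}$. The modes of $F$ beyond $N$ have size $N^{-k}$, and the scheme converges when $N^{-k}\delta^{-h}\to0$. We work directly in H\"older norms, along a slowly growing sequence of scales.

Several ingredients are classical. Resonances are removed by rotations, as in Moser--P\"oschel \cite{MP} and Eliasson \cite{E92,E01}. Small divisors are summed by R\"ussmann's argument \cite{R}. Our twists are a variant of the way periods are tracked in \cite{Kr,C2}. The contraction of high modes under a change of scale is familiar from renormalization \cite{KL}. Section \ref{ROT} controls the product of the sizes of the conjugation and of the constant part, as is done in \cite{CCYZ}. The main new points are the sharp rescaling of Lemma \ref{shrink}, its use at every scale, the construction of Section \ref{OPT}, and the bootstrap of Section \ref{ROT}.

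\subsection{Definitions and assumptions}

\textbf{Assumption:} Except in Section \ref{OPT}, there are fixed $0<\kappa<1$ and $\tau\geq\max(1,d-1)$ such that
\begin{equation}\label{dc}
|\la m,\omega\ra|\geq\kappa|m|^{-\tau}\quad\text{for all }m\in\Z^d\setminus\{0\}.
\end{equation}
We may suppose $n\geq2$. For $N\geq1$ we put
$$\delta(N)=\frac{\kappa}{n(nN)^\tau}.$$

\noindent\textbf{Notations:} Matrices carry the Hilbert--Schmidt norm $|\cdot|$ and its scalar product, while $\|\cdot\|$ is the operator norm. We write $K=G\cap O(n)$. For $P\in G$, let $p(P)$ be the larger of the norms of $\Ad P$ and $\Ad P^{-1}$ on $\cG$. Unless stated otherwise, constants $C$ depend only on $G,d,\kappa,\tau,k_0$ and on their subscripts.

We write $\|F\|_s$ for the $C^s$ norm on $\R^d$ and use the rescaled norms
$$|F|_{s,N}=\|F(\cdot/N)\|_s .$$
They decrease with $N$. For $N\geq1$ and $s\leq k$ they satisfy
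$$|FF'|_{s,N}\leq C_s|F|_{s,N}|F'|_{s,N},\qquad \|F\|_s\leq N^s|F|_{s,N}\leq C_kN^s|F|_{k,N}.$$
Fix an even Schwartz function $\varphi$ whose Fourier transform takes values in $[0,1]$, equals $1$ near $0$ and is supported in the unit ball. Let $\mathcal T_N$ be the convolution with $N^d\varphi(N\cdot)$. By Taylor's formula, $\|f-\varphi*f\|_s$ is at most $C_s$ times the homogeneous seminorm of $f$ of order $s$. Hence, for $L\geq1$,
\begin{equation}\label{smooth}
|\mathcal T_NF|_{s,N}\leq C_s\|F\|_0,\qquad |F-\mathcal T_NF|_{s,N}\leq C_sL^{-s}|F|_{s,N/L}.
\end{equation}

\Def A \textit{twist} is a homomorphism $c:\Z^d\to K$. A map $F:\R^d\to\cG$ is \textit{$c$-periodic} if $F(\theta+m)=c(m)^{-1}F(\theta)c(m)$ for all $m\in\Z^d$.

\Def A matrix $A\in\cG$ is \textit{$(c,r)$-normal} if $A=S+U$, where $S,U\in\cG$ commute with each other and with $c$, the matrix $S$ is normal, and $|U|\leq r$.

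\medskip
\noindent A subalgebra $\cL\subset\cG$ is called \textit{self-adjoint} if it is stable under transposition. We denote by $G_\cL$ the connected Lie group generated by $\exp\cL$. Besides the Iwasawa decomposition, we use the following standard facts about such an algebra (see \cite[Chapters I and VI]{Kn} and \cite[Chapter 9]{CM}).
\begin{itemize}
\item[(L1)] $\cL$ is the orthogonal sum of its center and of the semisimple algebra $[\cL,\cL]$. Both are self-adjoint, and the second contains all the nilpotent matrices of $\cL$.
\item[(L2)] Every nonzero nilpotent matrix of $\cL$ is $G_\cL$-conjugate to a matrix $E$ such that $H=\frac12[E,E^\top]$ satisfies $[H,E]=E$. Then $E,H,E^\top$ span a copy of $sl(2,\R)$. By the definition of $h$, the eigenvalues of $\ad H$ on $\cG$ lie in $[1-h,h-1]$.
\item[(L3)] If $\cL$ is semisimple, it contains the semisimple part of each of its elements. This part is $G_\cL$-conjugate to an element of a self-adjoint Cartan subalgebra, hence to a normal matrix.
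\end{itemize}

\section{A lemma on twisted cocycles}

Each step of the iteration has two parts. The first brings the constant closer to a normal matrix.

\begin{lem}\label{shrink}
For every $\mu>h-1$ there is $C_\mu$ with the following property. Let $\cL\subset\cG$ be a self-adjoint subalgebra, $X\in\cL$ and $r>0$. There exist $P\in G_\cL$ and commuting $S,U\in\cL$, with $S$ normal, such that
$$P^{-1}XP=S+U,\qquad |U|\leq r,\qquad p(P)\leq C_\mu\max(1,|X|/r)^\mu .$$
\end{lem}

\dem We use induction on $\dim\cL$, the case $\cL=0$ being trivial. The central component of $X$ and its transpose commute with $\cL$, so this component can be added to $S$ at the end. By (L1) we may thus assume that $\cL$ is semisimple. Let $\mathcal N$ be the cone of its nilpotent matrices. Choose $b,\beta\in(0,1)$, depending only on $h$ and $\mu$, such that
$$h-1\leq b\mu,\qquad e^{-1}(1+\beta)+e^{h-1}\beta\leq e^{-b}.$$

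\step{Near the nilpotent cone} Let $E\in\mathcal N\setminus\{0\}$. Write $E=gE_1g^{-1}$ with $g\in G_\cL$ and $E_1,H_1$ as in (L2). Take an Iwasawa decomposition of $G_\cL$ whose closed positive chamber contains $H_1$, and write $g=ug'$ with $u$ orthogonal and $g'$ in the solvable factor. The sum of the eigenspaces of $\ad H_1$ with eigenvalue at least $1$ is preserved by $\Ad g'$. So $E$ lies in the corresponding sum for the symmetric matrix $H=uH_1u^{-1}$. As $\ad H$ is a symmetric operator,
$$|e^{-H}Ee^{H}|\leq e^{-1}|E|,\qquad p(e^H)\leq e^{h-1}.$$
If $X\neq0$ and $\dist(X,\mathcal N)\leq\beta|X|$, apply this to a nearest point $E\in\mathcal N$. The choice of $\beta$ gives $|e^{-H}Xe^H|\leq e^{-b}|X|$ and $p(e^H)\leq e^{b\mu}$.

\step{Away from the nilpotent cone} We claim that if $\dist(X,\mathcal N)\geq\beta|X|>0$, then $X$ is conjugated into a proper self-adjoint subalgebra of $\cL$ by some $Q\in G_\cL$ with $\|Q^{\pm1}\|\leq C_\mu$.

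Fix $\cL$ first. By homogeneity and compactness it suffices to prove this near a given $X_0\notin\mathcal N$. By (L3), after a fixed conjugation the semisimple part of $X_0$ is normal. It is nonzero, so its centralizer $\cL'$ in $\cL$ is a proper self-adjoint subalgebra containing $X_0$. Since $\cL'$ is the generalized kernel of $\ad X_0$, we have $\cL=\cL'+[\cL,X_0]$. Thus $(Y,W)\mapsto e^YWe^{-Y}$, from $\cL\times\cL'$ to $\cL$, is a submersion at $(0,X_0)$. This proves the claim for $\cL$.

The constant obtained depends only on $\beta$ and on the $O(n)$-conjugacy class of $\cL$, and there are finitely many such classes. Indeed, there are finitely many real semisimple algebras of dimension at most $n^2$. Each has one Cartan involution up to automorphism, and finitely many representations of dimension $n$. By polar decomposition of an intertwiner, two equivalent representations which both turn the Cartan involution into $W\mapsto-W^\top$ are orthogonally equivalent.

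\step{Conclusion} Repeat the first operation as long as the current matrix $X'$ satisfies $|X'|>r$ and $\dist(X',\mathcal N)\leq\beta|X'|$. After $i$ repetitions, $|X'|\leq e^{-ib}|X|$ and the accumulated conjugation has $p\leq e^{ib\mu}$.

If we stop with $|X'|\leq r$, then $p\leq e^\mu\max(1,|X|/r)^\mu$ and we take $S=0$. Otherwise $|X'|>r$, $p\leq(|X|/|X'|)^\mu$, and the claim applies to $X'$. The induction hypothesis in the smaller algebra finishes the construction, at a further cost of at most $C_\mu(|X'|/r)^\mu$. $\Box$

\bigskip
\noindent The second part removes the low modes of the perturbation, whether they are resonant or not.

\begin{prop}\label{stepprop}
There is $C_*\geq1$, depending only on $n$, with the following property. Let $N\geq1$, $\delta=\delta(N)$, and let
\begin{itemize}
\item $c$ be a twist and $A=S+U$ a $(c,\delta/4)$-normal matrix,
\item $F$ be a continuous $c$-periodic map with $\|F\|_0\leq\delta$.
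\end{itemize}
Then there exist a smooth $c$-periodic map $Y:\R^d\to\cG$ and a smooth homomorphism $R:\R^d\to K$ commuting with $c$, such that
$$(e^YR)^*(A+F)=A'+F'$$
and, for the twist $c'(m)=c(m)R(m)$ and all $s\geq0$, $L\geq1$:
\begin{enumerate}
\item $A'=S'+U'$ is $(c',C_*\delta)$-normal, $|S'|\leq|S|$, and $F'$ is $c'$-periodic;
\item $|Y|_{s,N}\leq C_s\delta^{-1}\|F\|_0$ and $|R^{\pm1}|_{s,N}\leq C_s$;
\item $|F'|_{s,N}\leq C_s(L^{-s}+\delta^{-1}\|F\|_0)\,|F|_{s,N/L}$;
\item $R^*A$ is constant and $|A'-R^*A|+\|F'\|_0\leq C\|F\|_0$.
\end{enumerate}
Moreover, suppose that $G=SL(2,\R)$ and that $c$ takes values in $\{\pm Id\}$. Then $R(\theta)=e^{\pi\la m,\theta\ra J}$, where $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, $m\in\Z^d$ and $|m|\leq N$. If $m\neq0$, then $R^*A=xJ$ with $|x|\leq\delta$.
\end{prop}

\dem Let $\Pi_a$ be the orthogonal projections of $\C^n$ onto the joint eigenspaces of the commuting normal matrices $S$ and $c(m)$. On the range of $\Pi_a$ we have $S=\lambda_a$ and $c(m)=e^{2\pi i\la\chi_a,m\ra}$ for some $\chi_a\in\R^d$. The $\Pi_a$ are polynomials in $S$ and the $c(m)$, so they commute with $U$.

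The block $\Pi_aF\Pi_b$ is the product of $e^{2\pi i\la\chi_b-\chi_a,\theta\ra}$ and a periodic map. It therefore has a Fourier series with frequencies in $\Lambda_{ab}=\chi_b-\chi_a+\Z^d$, which satisfies Parseval's identity. Put
$$\Delta_{ab}(\xi)=2\pi i\la\xi,\omega\ra-\lambda_a+\lambda_b .$$
Call $(a,b,\xi)$ \textit{resonant} if $\xi\in\Lambda_{ab}$, $|\xi|\leq N$ and $|\Delta_{ab}(\xi)|<\delta$.

\step{Structure of the resonances} Regard a resonant triple as an edge from $a$ to $b$ with label $\xi$. Then $(b,a,-\xi)$ is also an edge. Along a closed path with at most $n$ edges, the labels add up to some $m\in\Z^d$ with $|m|\leq nN$ and $2\pi|\la m,\omega\ra|<n\delta$. By \eqref{dc}, $m=0$. Every closed path decomposes into such paths. Hence there are $\zeta_a\in\R^d$ with
\begin{equation}\label{pot}
\xi=\zeta_a-\zeta_b\quad\text{for every resonant }(a,b,\xi).
\end{equation}
In particular there are at most $n^2$ resonant triples.

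We take means over a connected component of this graph with the weights $\operatorname{rank}\Pi_a$. The $\zeta_a$ are uniquely determined by requiring that they have mean zero on each component, and then $|\zeta_a|\leq nN$. Complex conjugation permutes the $\Pi_a$, say by $a\mapsto\bar a$, and sends the edge $(a,b,\xi)$ to $(\bar a,\bar b,-\xi)$. By uniqueness, $\zeta_{\bar a}=-\zeta_a$.

\step{Non-resonant modes} The Fourier coefficient of $\mathcal T_NF$ at $\xi$ vanishes for $|\xi|>N$. It belongs to
$$\cG_\xi=\{W\in\cG\otimes\C:\ c(m)^{-1}Wc(m)=e^{2\pi i\la\xi,m\ra}W\text{ for all }m\in\Z^d\},$$
a space invariant under $\ad S$ and $\ad U$. The operator $D_\xi=2\pi i\la\xi,\omega\ra-\ad S$ multiplies the block $(a,b)$ by $\Delta_{ab}(\xi)$. Write this Fourier coefficient as $F^\res_\xi+W_\xi$, where $F^\res_\xi$ is the sum of its resonant blocks. This is a spectral decomposition for $D_\xi$, so both terms lie in $\cG_\xi$. Since $\ad U$ preserves the blocks and has norm at most $\delta/2$, we can define
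$$Y_\xi=\sum_{l\geq0}D_\xi^{-l-1}(\ad U)^lW_\xi\in\cG_\xi .$$
Its resonant blocks vanish, and the others satisfy
$$|\Pi_aY_\xi\Pi_b|\leq2\,|\Pi_aW_\xi\Pi_b|\,/\,|\Delta_{ab}(\xi)|.$$

Let $F^\res,W,Y$ be the trigonometric polynomials with these coefficients. The coefficients at $\xi$ and $-\xi$ are complex conjugate, so the three maps are $\cG$-valued. They are $c$-periodic, and $\partial_\omega Y=[A,Y]+W$.

For fixed $a,b$, the numbers $\Delta_{ab}(\xi)$ with $\xi\in\Lambda_{ab}$ and $|\xi|\leq N$ lie on a vertical line, and they are $\delta$-separated by \eqref{dc}. So the sum of $|\Delta_{ab}(\xi)|^{-2}$ over the non-resonant ones is at most $C\delta^{-2}$. The Cauchy--Schwarz inequality and Parseval's identity give $\sum_\xi|Y_\xi|\leq C\delta^{-1}\|F\|_0$. All the frequencies have length at most $N$. Using \eqref{smooth} for $W=\mathcal T_NF-F^\res$, we get
\begin{equation}\label{YW}
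|Y|_{s,N}\leq C_s\delta^{-1}\|F\|_0\leq C_s,\qquad |F^\res|_{s,N}+|W|_{s,N}\leq C_s\|F\|_0 .
\end{equation}

Let $\Phi=\int_0^1e^{-t\ad Y}dt$. Then $e^{-Y}\partial_\omega e^Y=\Phi\,\partial_\omega Y$ and $e^{-Y}Ae^Y=A+\Phi[A,Y]$. Hence $(e^Y)^*(A+F)=A+F^\res+F''$, where
\begin{equation}\label{err}
F''=(F-\mathcal T_NF)+(e^{-\ad Y}-1)F-(\Phi-1)W .
\end{equation}
By \eqref{smooth} and \eqref{YW}, $F''$ satisfies the bound in property 3.

\step{Resonant modes} Let $\lambda'_a$ be the mean of the $\lambda_b$ over the component of $a$, and put
$$H^0(\theta)=2\pi i\sum_a\la\zeta_a,\theta\ra\Pi_a,\qquad S^0=\sum_a\lambda'_a\Pi_a .$$
These matrices are real, $H^0(\theta)$ is skew-symmetric, and $|S^0|\leq|S|$. The numbers $\lambda_a-2\pi i\la\zeta_a,\omega\ra$ vary by less than $\delta$ along an edge and have mean $\lambda'_a$. Together with \eqref{pot}, this gives
\begin{equation}\label{rel}
\begin{gathered}
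|S-H^0(\omega)-S^0|\leq n^{3/2}\delta,\\
[H^0(\theta),F^\res_\xi]=2\pi i\la\xi,\theta\ra F^\res_\xi,\qquad [S^0,F^\res_\xi]=0 .
\end{gathered}
\end{equation}

The matrices $H^0(\theta)$ and $S^0$ need not lie in $\cG$, so we project them. Let $\pr$ be the orthogonal projection of $gl(n,\R)$ onto $\cG$, extended $\C$-linearly. As $G$ is stable under transposition, $\pr$ commutes with transposition, with $\ad\cG$ and with $\Ad G$. Set
$$H(\theta)=\pr H^0(\theta),\qquad S'=\pr S^0 .$$
Applying $\pr$ shows that \eqref{rel} holds for $H,S'$ in place of $H^0,S^0$.

Let $V$ be any real matrix in the span of the $\Pi_a$. Then $\pr V$ commutes with $S$, $U$ and $c$, because $V$ does. It therefore commutes with the $\Pi_a$, and so with any other such matrix $V'$. As $\pr V\in\cG$, it also commutes with $\pr V'$. It follows that $S'$ is normal, and that $R(\theta)=e^{H(\theta)}$ is a homomorphism into $K$ commuting with $S,U,c$ and $S'$. The bound $|\zeta_a|\leq nN$ gives $|R^{\pm1}|_{s,N}\leq C_s$.

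By \eqref{rel}, $R^{-1}F^\res R$ is the constant $F^\res(0)$, whose norm is at most $n^2\|F\|_0$. Put
$$A'=R^*(A+F^\res)=A-H(\omega)+F^\res(0),\quad U'=A'-S',\quad F'=R^{-1}F''R .$$
Both $A'$ and $F'$ are $c'$-periodic, so the constant $A'$ commutes with $c'$. The matrix $S'$ commutes with $c'$ and $A'$, and $|U'|\leq C_*\delta$ by \eqref{rel}. Properties 1--4 follow.

\step{The case of $SL(2,\R)$} Here $\Lambda_{ab}=\Z^d$, and $S$ is symmetric or a multiple of $J$. If $S$ is symmetric, the $\lambda_a$ are real, so all labels vanish by \eqref{dc} and $R=Id$. If $S=yJ\neq0$, then $U=uJ$ with $|u|\leq\delta/4$. Either $R=Id$, or the two eigenspaces of $J$ are joined by an edge with label $m\neq0$, where $|2\pi\la m,\omega\ra-2y|<\delta$. In that case $\zeta_a=\pm m/2$, $H(\theta)=\pi\la m,\theta\ra J$ and $R^*A=(y+u-\pi\la m,\omega\ra)J$. $\Box$

\section{Almost reducibility}\label{AR}

The twist is left free during the iteration. The next lemma will remove it at the end.

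\begin{lem}\label{period}
There are an integer $q\geq1$ and a constant $C$, depending only on $G$, with the following property. For every $g\in K$ there is a skew-symmetric $W\in\cG$ such that $|W|\leq C$, $e^{qW}=g^q$, and $W$ commutes with every element of $G\cup\cG$ that commutes with $g$. For the groups listed in Theorem \ref{main}, $q$ can be taken as stated there.
\end{lem}

\dem Let $q_0$ be the number of components of $K$. Up to conjugation in $K$, $g_0=g^{q_0}$ lies in a fixed maximal torus $T$. Let $w_1,\dots,w_n$ be the characters by which $T$ acts on $\C^n$, and let
$$T'=\{t\in T:\ w_a(t)=w_b(t)\text{ whenever }w_a(g_0)=w_b(g_0)\}.$$
This closed subgroup contains $g_0$ and consists of polynomials in $g_0$. Only finitely many subgroups $T'$ can occur. Let $q/q_0$ be a common multiple of their numbers of components. Then $g^q$ lies in the identity component of $T'$, and it has a logarithm $qW$ of bounded norm in the Lie algebra of $T'$.

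For $GL(n,\C)$ and $U(n)$, take for $W$ the principal logarithm of the unitary matrix $g$. For the other listed groups, take $W=0$ on $\ker(g+Id)$ and the principal logarithm of $g$ on the orthogonal complement. This $W$ is a real skew-symmetric polynomial in $g$, with $e^{2W}=g^2$. It commutes with the complex structure when $g$ does, and it has complex trace zero when $g\in SU(2)$. So it lies in $\cG$ in each case. $\Box$

\bigskip
\noindent For an integer $L_0\geq2$, to be chosen below, set
$$L_j=L_0+j,\qquad N_0=1,\qquad N_{j+1}=L_jN_j,\qquad \delta_j=\delta(N_j).$$
We write $x_j\leq N_j^{a+o(1)}$ if $x_j=O(N_j^{a+\eta})$ for every $\eta>0$, where the implied constant may depend on all the data. Since $N_j\geq j!$, we have $C^jL_j^C\leq N_j^{o(1)}$ for any $C$.

\begin{thm}\label{quant}
Let $k_0>h\tau$ and $A\in\cG$. There exist $L_0$ and $\epsilon_0>0$ such that, for every $F\in C^{k_0}(\T^d,\cG)$ with $\|F\|_{k_0}\leq\epsilon_0$, there are
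\begin{itemize}
\item twists $c_j$ and smooth maps $B_j:\R^d\to G$ with $B_j(\theta+m)=B_j(\theta)c_j(m)$,
\item a bounded sequence $A_j\in\cG$, with $A_j$ commuting with $c_j$,
\item $c_j$-periodic maps $F_j$,
\end{itemize}
such that $B_j^*(A+F)=A_j+F_j$. For every $s\geq0$, and every finite $k\geq k_0$ such that $F\in C^k$,
\begin{equation}\label{final}
|\Ad B_j^{\pm1}|_{s,N_j}\leq N_j^{(h-1)\tau+o(1)},\qquad |F_j|_{k,N_j}\leq N_j^{(h-1)\tau-k+o(1)}.
\end{equation}
The number $\epsilon_0$ depends only on $G,d,\kappa,\tau,k_0$ and an upper bound for $|A|$. It can also be chosen the same for all normal $A$.
\end{thm}

\dem Fix $\mu_0>h-1$ such that $\gamma=(\mu_0+1)\tau<k_0$. We construct the sequences so that $A_j$ is $(c_j,C_*\delta_j)$-normal and
\begin{equation}\label{ind}
u_j:=L_j^{k_0+\gamma}\,\delta_j^{-1}|F_j|_{k_0,N_j}\leq2^{-j}.
\end{equation}

\step{First step} Let $c_0$ be trivial. Lemma \ref{shrink} gives a constant $B_0$, with $p(B_0)\leq C(1+|A|)^h$, such that $A_0=B_0^{-1}AB_0$ is $(c_0,\delta_0)$-normal. If $A$ is normal, take $B_0=Id$. Put $F_0=B_0^{-1}FB_0$. Once $L_0$ is fixed, \eqref{ind} holds for $j=0$ provided $\epsilon_0$ is small enough.

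\step{Induction step} Write $A_j=S_j+U_j$. The centralizer of $S_j$ and $c_j$ in $\cG$ is self-adjoint and contains $U_j$. Apply Lemma \ref{shrink} to $U_j$ in this algebra, with $r=\delta_{j+1}/4$. For each $\mu>h-1$ we obtain $P_j\in G$, commuting with $c_j$, such that
\begin{equation}\label{pj}
\tilde A_j=P_j^{-1}A_jP_j\text{ is }(c_j,\delta_{j+1}/4)\text{-normal},\qquad p_j:=p(P_j)\leq C_\mu L_j^{\mu\tau}.
\end{equation}
Among all $P_j$ which commute with $c_j$ and have the first property, choose one for which $p_j$ is at most twice the infimum. Then \eqref{pj} holds for all $\mu>h-1$ at once. Nothing else about $P_j$ will be used in this proof.

Put $\tilde F_j=P_j^{-1}F_jP_j$ and $f_j=\|\tilde F_j\|_0$. Since $\delta_j/\delta_{j+1}=L_j^\tau$, \eqref{ind} and \eqref{pj} with $\mu=\mu_0$ give, for $L_0$ large,
\begin{equation}\label{fj}
\delta_{j+1}^{-1}f_j\leq C2^{-j}L_j^{-k_0}\leq2^{-j}.
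\end{equation}
So Proposition \ref{stepprop} applies to $\tilde A_j+\tilde F_j$ with $N=N_{j+1}$. It produces $Y_j$, $R_j$, $c_{j+1}$, $A_{j+1}$ and $F_{j+1}$. The map
$$B_{j+1}=B_jP_je^{Y_j}R_j$$
satisfies $B_{j+1}(\theta+m)=B_{j+1}(\theta)c_{j+1}(m)$. Property 3 with $L=L_j$ gives
\begin{equation}\label{rec}
|F_{j+1}|_{s,N_{j+1}}\leq C_sp_j\left(L_j^{-s}+2^{-j}L_j^{-k_0}\right)|F_j|_{s,N_j}.
\end{equation}
Taking $s=k_0$ and using $L_{j+1}\leq2L_j$, we find $u_{j+1}\leq CL_j^{\gamma-k_0}u_j$, with $C$ independent of $j$ and $L_0$. As $\gamma<k_0$, we can fix $L_0$ so large that \eqref{fj} holds and $u_{j+1}\leq u_j/2$. This closes the induction.

\step{Convergence} Let $b_j=p_0\cdots p_{j-1}$, with $b_0=1$. By \eqref{pj},
\begin{equation}\label{bj}
b_j\leq N_j^{(h-1)\tau+o(1)}.
\end{equation}
Since $2^{-j}\leq C_kL_j^{-k}$, we can iterate \eqref{rec} with $s=k$. For $B_j$ we use property 2 of the proposition. This yields
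\begin{equation}\label{withb}
|F_j|_{k,N_j}\leq b_jN_j^{-k+o(1)},\qquad |\Ad B_j^{\pm1}|_{s,N_j}\leq b_jN_j^{o(1)},
\end{equation}
and \eqref{final} follows.

To bound $A_j$, let $\nu(X)$ be the $\ell^2$ norm of the list of eigenvalues of $X$. If $S+U$ is $(c,r)$-normal, simultaneous unitary triangularization shows that $\nu(S+U)$ differs from $|S|$ by at most $r$. By property 1,
$$\nu(A_{j+1})\leq\nu(\tilde A_j)+C\delta_{j+1}=\nu(A_j)+C\delta_{j+1}.$$
Hence $|A_j|\leq\nu(A_j)+2C_*\delta_j$ is bounded. $\Box$

\bigskip
\noindent\textbf{Proof of Theorem \ref{main}:} Apply Lemma \ref{period} to the values of $c_j$ on the standard basis of $\Z^d$. The resulting matrices $W_{j,1},\dots,W_{j,d}$ commute with $A_j$ and $c_j$, hence with each other. Put $W_j(\theta)=\sum_i\theta_iW_{j,i}$ and $Z_j=B_je^{-W_j}$. Then
\begin{equation}\label{Ztw}
Z_j(\theta+m)=Z_j(\theta)\,c_j(m)e^{-W_j(m)},
\end{equation}
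so $Z_j$ is $q\Z^d$-periodic. Moreover
$$Z_j^*(A+F)=A_j+W_j(\omega)+e^{W_j}F_je^{-W_j}.$$
The constant $A_j+W_j(\omega)$ is bounded. By \eqref{final}, the last term has $C^s$ norm at most $N_j^{s+(h-1)\tau-k+o(1)}$. The sequence $Z_j$ does not depend on $k$, so the first assertion is proved, including for $k=\infty$.

Suppose now that $F$ is smooth. The map $A+F-B_jF_jB_j^{-1}$ is smooth and $\Z^d$-periodic, and $Z_j$ reduces it to $A_j+W_j(\omega)$. By \eqref{final} with $k$ arbitrarily large, it tends to $A+F$ in $C^\infty$. If $F\in C^k$ with $k$ an integer, first approximate $F$ in $C^k$ by convolution with smooth probability densities. This does not increase $\|F\|_{k_0}$, so the second assertion follows. $\Box$

\rem Consider a discrete-time cocycle $x\mapsto e^Ae^{f(x)}$ over a translation $\alpha$ of $\T^{d-1}$ with $\dist(\la m,\alpha\ra,\Z)\geq\kappa|m|^{-\tau}$ for $m\neq0$. Then $\omega=(\alpha,1)$ satisfies \eqref{dc}. Take $\chi\in C_c^\infty(0,1)$ of integral $1$ and define
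$$F(x+t\alpha,t)=\chi(t)e^{tA}f(x)e^{-tA},\qquad 0\leq t\leq1.$$
Then $\|F\|_k\leq C_{k,A,\alpha}\|f\|_k$, and the cocycle of $A+F$ satisfies $X^1(x,0)=e^Ae^{f(x)}$. By \eqref{Ztw}, $Z_j(x,1)$ and $Z_j(x,0)$ differ by a constant right factor in $K$. Hence the maps $Z_j(\cdot,0)$ almost reduce $e^Ae^f$, with the same exponents. In the same way, the map $Z$ of Section \ref{ROT}, which satisfies $Z(\theta+m)=\pm Z(\theta)$, reduces it. Every element of $SL(2,\R)$ has the form $\pm e^A$, so all constants are covered in that group.

\section{Optimality of the regularity}\label{OPT}

To prove Theorem \ref{sharp}, we embed a cocycle which is not almost reducible at a very slow time scale. We first give two obstructions to almost reducibility.

\begin{lem}\label{obs}
Let $X$ be the cocycle of $M:\T^d\to\cG$.
\begin{enumerate}
\item If $M$ is almost reducible in $C^0$, then $\frac1t\log\|X^t(\theta)\|$ converges to a constant, uniformly in $\theta$, as $t\to+\infty$.
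\item Suppose $h=1$, and let $\bar X^t$ be the restriction of $\Ad X^t$ to $[\cG,\cG]$. If $M$ is smooth and almost reducible in $C^1$, then $\frac1t\|d_\theta\bar X^t\|_0\to0$.
\end{enumerate}
\end{lem}

\dem Let $X_j$ be the cocycle of $Z_j^*M=A_j+F_j$, so that
$$X^t(\theta)=Z_j(\theta+t\omega)X_j^t(\theta)Z_j(\theta)^{-1}.$$

1. We may assume $A_j\to A_\infty$. Let $\gamma$ be the largest real part of an eigenvalue of $A_\infty$. Split $\R^n=V_+\oplus V_-$, where $V_+$ corresponds to the eigenvalues of real part $\gamma$ and $V_-$ to the others. Given a small $\eta>0$, choose a scalar product making $V_\pm$ orthogonal, such that the symmetric part of $A_\infty$ is within $\eta$ of $\gamma$ on $V_+$ and is at most $\gamma-2\eta$ on $V_-$. For $j$ large, all solutions of $A_j+F_j$ grow at rate at most $\gamma+2\eta$. The cone $|v_-|\leq|v_+|$ is forward invariant, and inside it $|v_+|$ grows at rate at least $\gamma-2\eta$. For fixed $j$ the maps $Z_j^{\pm1}$ are bounded, and $\eta$ is arbitrary, so the limit is $\gamma$, uniformly.

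2. The semisimple algebra $[\cG,\cG]$ has no nonzero nilpotent element, so it is compact. Thus $\Ad G$ acts on it by isometries of the Killing norm. Duhamel's formula gives $\|d_\theta\bar X_j^t\|_0\leq Ct\|F_j\|_1$. Hence $\limsup\frac1t\|d_\theta\bar X^t\|_0\leq C\|F_j\|_1$ for every $j$. $\Box$

\bigskip
\noindent If $h>1$, choose $E,H\in\cG$ as in (L2) with $(\ad E)^{2h-2}\neq0$. If $h=1$, put $E=H=0$. In both cases let
$$\cV=\{V\in\cG:[H,V]=(1-h)V\}\neq0,\qquad \Omega=2\pi(E-E^\top).$$
Finite-dimensional representations of $sl(2,\R)$ integrate to $SL(2,\R)$. So $e^\Omega=Id$, and $\Ad e^{\Omega/4}$ sends $H$ to $-H$, hence $\cV$ to $\cV^\top$. The Lie algebra $\cL$ generated by the spaces $e^{-t\Omega}\cV e^{t\Omega}$, $t\in\R$, is therefore self-adjoint.

If $h>1$, the elements of $\cV$ are nilpotent, and (L2) gives a nontrivial homomorphism $\phi:SL(2,\R)\to G_\cL$. If $h=1$, then $\cL=\cG$. As $\cG$ is not abelian, there is then a nontrivial homomorphism $\phi:SU(2)\to G_\cL$.

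\begin{lem}\label{control}
Let $\Sigma$ be a compact manifold, possibly with boundary, and let $\mathcal A:\Sigma\to G_\cL$ be smooth and homotopic to a constant. There are an integer $T\geq1$ and a smooth map $v:[0,T]\times\Sigma\to\cV$, vanishing near $t=0$ and $t=T$, such that the solution of
$$X'=(\Omega+v(t,y))X,\qquad X(0)=Id,$$
satisfies $X(T)=\mathcal A(y)$ for all $y\in\Sigma$.
\end{lem}

\dem We use Chow's theorem in the following form (see \cite{Ju}): if a set of vectors generates the Lie algebra of a Lie group, then some finite product of the corresponding one-parameter subgroups is a submersion at some point. So there are $V_i\in\cV$ and $t_i\in\R$ such that
$$w(s)=\exp(s_le^{-t_l\Omega}V_le^{t_l\Omega})\cdots\exp(s_1e^{-t_1\Omega}V_1e^{t_1\Omega})$$
is a submersion $\R^l\to G_\cL$ at some $s^0$. Appending the same factors in the reverse order, with new variables, we may assume $w(s^0)=Id$. Adding integers to the $t_i$, we may assume $0<t_1<\dots<t_l<T_0$ with $T_0$ an integer.

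Let $\chi_\eta$ be a smooth bump of integral $1$ rescaled to width $\eta$. Let $w_\eta(s)$ be the value of $X(T_0)$ for $v(t)=\sum_is_i\chi_\eta(t-t_i)V_i$. The matrix $e^{-t\Omega}X(t)$ solves the equation on $G_\cL$ with coefficient $e^{-t\Omega}v(t)e^{t\Omega}$. Rescaling time within each bump shows that $w_\eta\to w$ in $C^1$ near $s^0$ as $\eta\to0$. For a fixed small $\eta$, the map $w_\eta$ therefore has a smooth right inverse on a neighbourhood $\mathcal O$ of $Id$ in $G_\cL$.

This proves the lemma for maps with values in $\mathcal O$. By subdividing a smooth homotopy from $Id$ to $\mathcal A$, we write $\mathcal A$ as a finite product of such maps. It remains to concatenate the corresponding functions $v$. $\Box$

\bigskip
\noindent\textbf{Proof of Theorem \ref{sharp}:}

\step{The model} Suppose $h>1$. For $(x,z)\in\Sigma=\T\times[-6,6]$ let
$$\mathcal A(x,z)=\phi(S_z(x)),\qquad S_z(x)=\begin{pmatrix}z-4\cos2\pi x&-1\\1&0\end{pmatrix}.$$
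This map is homotopic to a constant. Given an irrational $\alpha$, take $z=z(\alpha)\in[-6,6]$ in the spectrum of the corresponding almost Mathieu operator. Over the rotation by $\alpha$, the cocycle $S_z$ has Lyapunov exponent at least $\log2$ \cite{H}, and it is not uniformly hyperbolic \cite{Jo}. In $SL(2,\R)$, uniform exponential growth implies uniform hyperbolicity \cite{Y}. So the growth rates of the iterates of $S_z$ do not converge uniformly. The same holds for $\mathcal A(\cdot,z)$, because the Cartan decomposition gives $\log\|\phi(S)\|=\ell\log\|S\|+O(1)$ for some $\ell\geq1$.

Suppose $h=1$. Let $\mathcal A(x,z)=\phi(\operatorname{diag}(e^{2\pi ix},e^{-2\pi ix}))$ and $z(\alpha)=0$. This map is homotopic to a constant, since $SU(2)$ is simply connected. It equals $e^{xW}$ with $0\neq W\in[\cG,\cG]$, and its $j$-th iterate is $e^{(jx+j(j-1)\alpha/2)W}$. The $x$-derivative of the adjoint action of this iterate grows linearly in $j$.

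In both cases, fix $T$ and $v$ given by Lemma \ref{control}.

\step{Two slow frequencies} For an integer $Q\geq1$, let $\psi(Q)$ be the minimum of $|\la m,\omega\ra|$ over $m\in\Z^d$ with $0<|m|_\infty\leq Q$. By Dirichlet's principle, $0<\psi(Q)\leq C_\omega Q^{1-d}$. Hence $\psi(Q+1)<\psi(Q)$ for infinitely many $Q$. For such a $Q$, choose minimizers $m_1,m_2$ with
$$\la m_1,\omega\ra=\psi(Q),\qquad\la m_2,\omega\ra=\psi(Q+1).$$
They are not collinear, since $|m_2|_\infty>|m_1|_\infty$. So $\alpha=\psi(Q+1)/\psi(Q)\in(0,1)$ is irrational.

Define $\tilde v:\T^2\to\cV$ by $\tilde v(u,x+u\alpha)=v(Tu,x,z(\alpha))$ for $0\leq u\leq1$. This map is smooth, and each of its $C^k$ norms is bounded independently of $Q$. Put
$$\epsilon=T\psi(Q),\qquad M(\theta)=\epsilon\big(\Omega+\tilde v(\la m_1,\theta\ra,\la m_2,\theta\ra)\big).$$
For every $x$ there is $\theta$ with $\la m_1,\theta\ra=0$ and $\la m_2,\theta\ra=x$. At such a point and at time $j/\psi(Q)$, the cocycle of $M$ equals the $j$-th iterate of $\mathcal A(\cdot,z(\alpha))$ at $x$, over the rotation by $\alpha$. By Lemma \ref{obs}, $M$ is not almost reducible in $C^0$ if $h>1$, nor in $C^1$ if $h=1$.

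\step{Rescaling} Conjugation by the constant $e^{\log(2\pi\epsilon)H}$ multiplies the eigenspace of $\ad H$ with eigenvalue $a$ by $(2\pi\epsilon)^{-a}$. It turns $M$ into $E+F$, where
$$F(\theta)=-(2\pi\epsilon)^2E^\top+(2\pi)^{h-1}\epsilon^h\,\tilde v(\la m_1,\theta\ra,\la m_2,\theta\ra).$$
Thus $\|F\|_k=O(Q^{-2(d-1)}+Q^{k-h(d-1)})$. This tends to $0$ for $k<h(d-1)$, which proves the theorem with $A=E$. $\Box$

\section{Application to the fibered rotation number}\label{ROT}

Let $G=SL(2,\R)$, so that $h=2$. The \textit{fibered rotation number} $\rho(M)$ is the mean angular velocity of any nonzero solution of the system with coefficient $M$. We use two standard properties. First,
\begin{equation}\label{rot}
|\rho(M)-x|\leq\sup_\theta\|M(\theta)-xJ\|\quad\text{for all }x\in\R.
\end{equation}
Second, $\rho(B^*M)=\rho(M)-\pi\la m,\omega\ra$ if $B:2\T^d\to G$ is homotopic to $e^{\pi\la m,\theta\ra J}$.

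\bigskip
\noindent\textbf{Proof of Theorem \ref{red}:} We run the scheme of Theorem \ref{quant} with an explicit choice of $P_j$. The construction does not depend on $k$, so we may assume $k$ finite.

\step{Choice of $P_j$} In a suitable direct orthonormal basis, $A_j=\left(\begin{smallmatrix}0&u\\w&0\end{smallmatrix}\right)$ with $|u|\geq|w|$. In that basis let
$$P_j=\operatorname{diag}(p_j^{1/2},p_j^{-1/2}),\qquad p_j=\max\left(1,\frac{|u|}{\max(\sqrt{|uw|},\,\delta_{j+1}/8)}\right).$$
Then $p(P_j)=p_j$, and $\tilde A_j$ has entries $u/p_j$ and $p_jw$. Either $\tilde A_j$ is normal or $\|\tilde A_j\|\leq\delta_{j+1}/8$. Moreover
\begin{equation}\label{expl}
\|\tilde A_j\|=\|A_j\|/p_j,\qquad p_j>1\ \Rightarrow\ \|\tilde A_j\|\geq\delta_{j+1}/8 .
\end{equation}
If $S_j\neq0$, then $U_j$ is a multiple of $S_j$, so $A_j$ is normal and $p_j=1$. If $S_j=0$, then $p_j\leq8C_*L_j^\tau$. By induction all twists take values in $\{\pm Id\}$. So \eqref{pj} holds and the proof of Theorem \ref{quant} applies. This fixes $L_0$ and $\epsilon_0$. In the rest of the proof, constants may depend on all the data.

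We have $R_j=e^{\pi\la m_j,\theta\ra J}$ with $|m_j|\leq N_{j+1}$. Put
$$M_j=m_0+\dots+m_{j-1},\quad \Psi_j(\theta)=e^{\pi\la M_j,\theta\ra J},\quad \rho_j=\rho-\pi\la M_j,\omega\ra.$$
Then $|M_j|\leq2N_j$ and $\rho_j=\rho(A_j+F_j)=\rho(\tilde A_j+\tilde F_j)$. By \eqref{withb} and Proposition \ref{stepprop},
\begin{equation}\label{fY}
f_j\leq b_jN_j^{-k+o(1)},\qquad |Y_j|_{s,N_{j+1}}\leq b_jN_j^{\tau-k+o(1)}.
\end{equation}
Property 4 and the last assertion of that proposition, together with \eqref{rot}, give
\begin{align}
m_j=0\ &\Rightarrow\ \|A_{j+1}-\tilde A_j\|\leq Cf_j,\label{nr}\\
m_j\neq0\ &\Rightarrow\ \|A_{j+1}-\rho_{j+1}J\|\leq Cf_j\ \text{ and }\ |\rho_{j+1}|\leq\delta_{j+1}+Cf_j.\label{rs}
\end{align}
To pass to the limit we use the following remark. If $\hat B_j\to Z$ and $\hat B_j^*(A+F)\to A_\infty$ uniformly, then $\partial_\omega\hat B_j$ converges uniformly, and $Z^*(A+F)=A_\infty$.

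\step{Rational case} Let $\rho=\pi\la M,\omega\ra$ with $M\in\Z^d$. Suppose that $j$ is large and $m_j\neq0$. Then
$$|M-M_{j+1}|\leq|M|+2N_j+N_{j+1}\leq2N_{j+1},$$
while \eqref{rs} and \eqref{fj} give
$$\pi|\la M-M_{j+1},\omega\ra|\leq2\delta_{j+1}=\kappa(2N_{j+1})^{-\tau}.$$
So $M_{j+1}=M$ by \eqref{dc}. This cannot hold for two successive indices with $m_j\neq0$. Hence there is $j_0$ such that $m_j=0$ for all $j\geq j_0$.

For $j\geq j_0$ put $Q_j=P_{j_0}\cdots P_{j-1}$ and $\hat B_j=B_jQ_j^{-1}$. By \eqref{bj} and \eqref{fY},
$$\hat B_{j+1}=\hat B_j\exp(Q_{j+1}Y_jQ_{j+1}^{-1}),\qquad \|Q_{j+1}Y_jQ_{j+1}^{-1}\|_s\leq N_j^{s+3\tau-k+o(1)}.$$
So $\hat B_j$ converges in $C^s$ for $s<k-3\tau$. Next,
$$\hat B_j^*(A+F)=Q_jA_jQ_j^{-1}+Q_jF_jQ_j^{-1}.$$
The second term is bounded by $N_j^{2\tau-k+o(1)}$. By \eqref{nr}, so are the increments $Q_{j+1}(A_{j+1}-\tilde A_j)Q_{j+1}^{-1}$ of the first term. Thus $\hat B_j^*(A+F)$ converges uniformly to a constant, and assertion 2 follows.

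\step{Diophantine case, growth of $b_j$} Let $r=r(j)$ be the largest $r\leq j$ such that $r=0$ or $m_{r-1}\neq0$. Then $\Psi_j=\Psi_r$ and $\rho_j=\rho_r$, and $|\rho_r|\geq C^{-1}N_r^{-\sigma}$ by \eqref{dcrho}. We shall show that $b_j$ is bounded.

Suppose that $b_j\leq N_j^{\beta+o(1)}$ for some $\beta\in[0,\tau]$. By \eqref{bj}, this is true for $\beta=\tau$. Then $b_{i+1}f_i\leq N_{i+1}^{2\beta-k+o(1)}$, and $2\beta-k<0$. For $r\leq i<j$, \eqref{expl} and \eqref{nr} give
$$b_{i+1}\|A_{i+1}\|\leq b_i\|A_i\|+Cb_{i+1}f_i .$$
By \eqref{rs}, $b_r\|A_r\|\leq b_r|\rho_r|+Cb_rf_{r-1}$ if $r\geq1$, while $b_0\|A_0\|\leq C$. Also $b_{j+1}\|\tilde A_j\|=b_j\|A_j\|$, and $|\rho_r|\leq\|\tilde A_j\|+f_j$ by \eqref{rot}. Combining these facts, we get for every $\eta>0$
$$b_{j+1}\max(|\rho_r|,\|\tilde A_j\|)\leq b_r|\rho_r|+C_\eta N_r^{2\beta-k+\eta}.$$
When $p_j>1$, divide by the maximum and use \eqref{expl}. The result is
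\begin{equation}\label{boot}
b_{j+1}-b_r\leq C_\eta N_r^{2\beta-k+\eta}\min(N_r^\sigma,N_{j+1}^\tau),\qquad r=r(j).
\end{equation}
When $p_j=1$ we have $b_{j+1}=b_j$, so \eqref{boot} is trivial if $j=r$ and follows from the preceding index if $j>r$. It therefore holds for all $j$.

Put $g=k-\max(2\tau,\sigma)>0$ and $\beta'=\max(0,\beta-\frac{g\tau}{2\sigma})$. The minimum in \eqref{boot} is at most $N_r^{\sigma(1-\beta'/\tau)}N_{j+1}^{\beta'}$, and
$$2\beta-k+\sigma\Big(1-\frac{\beta'}\tau\Big)\leq\frac\beta\tau\,2\tau+\Big(1-\frac\beta\tau\Big)\sigma-k+\frac g2\leq-\frac g2 .$$
With $\eta=g/4$ we obtain $b_{j+1}-b_r\leq CN_r^{-g/4}N_{j+1}^{\beta'}$. Summing over the successive values of $r$ gives $b_j\leq CN_j^{\beta'}$. So $\beta$ can be replaced by $\beta'$. After finitely many repetitions $\beta'=0$, and $b_j$ is bounded.

\step{Diophantine case, convergence} We have $p_j-1\leq b_{j+1}-b_j$. So \eqref{boot} with $\beta=0$ gives
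$$\sum_{j:\ r(j)=r}(p_j-1)\leq C_\eta N_r^{\sigma-k+\eta}.$$
This time let $\hat B_j=B_j\Psi_j^{-1}$. Then $\hat B_{j+1}=\hat B_j(\Psi_jP_j\Psi_j^{-1})\exp(\Psi_jY_j\Psi_j^{-1})$, where
$$\|\Psi_jP_j\Psi_j^{-1}-Id\|_s\leq C_sN_{r(j)}^s(p_j-1),\qquad \|\Psi_jY_j\Psi_j^{-1}\|_s\leq N_j^{s+\tau-k+o(1)}.$$
For $s<k-\sigma$ both bounds are summable in $j$, so $\hat B_j$ converges in $C^s$.

If $m_j\neq0$ infinitely often, then by \eqref{rs}
$$\hat B_j^*(A+F)=\rho J+\Psi_j(A_j-\rho_jJ+F_j)\Psi_j^{-1}$$
tends uniformly to $\rho J$ along a subsequence. Otherwise $\Psi_j$ is eventually constant in $j$, so $B_j$ itself converges in $C^s$. As $A_j$ is bounded, $B_j^*(A+F)=A_j+F_j$ then tends uniformly to a constant along a subsequence. In both cases assertion 1 follows. $\Box$

\bigskip
\noindent We end with the Schr\"odinger operator $-\frac{d^2}{dt^2}+V(\theta+t\omega)$. Its cocycle at energy $\lambda$ has coefficient $A_\lambda+F$, where
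$$A_\lambda=\begin{pmatrix}0&-\lambda\\1&0\end{pmatrix},\qquad F=\begin{pmatrix}0&V\\0&0\end{pmatrix}.$$
By Johnson's theorem \cite{Jo}, $\lambda$ lies in the spectrum exactly when this cocycle is not uniformly hyperbolic.

\begin{thm}
Let $k_0>2\tau$. There is $\epsilon_0>0$, depending only on $d,\kappa,\tau,k_0$, such that if $\|V\|_{k_0}\leq\epsilon_0$, then
\begin{itemize}
\item the conclusions of Theorems \ref{main} and \ref{red} hold for $A_\lambda+F$, for every $\lambda\in\R$;
\item the Lyapunov exponent vanishes on the whole spectrum.
\end{itemize}
On the other hand, if $d\geq2$ and $k<2(d-1)$, there are smooth potentials of arbitrarily small $C^k$ norm for which $\lambda=0$ is in the spectrum and has a positive Lyapunov exponent.
\end{thm}

\dem For $|\lambda|\leq1$ the matrix $A_\lambda$ is bounded. For $|\lambda|>1$, conjugation by $\operatorname{diag}(|\lambda|^{1/4},|\lambda|^{-1/4})$ makes $A_\lambda$ normal and divides $V$ by $|\lambda|^{1/2}$. By Theorem \ref{quant}, $\epsilon_0$ can thus be chosen independently of $\lambda$. If the Lyapunov exponent at $\lambda$ is positive, Lemma \ref{obs} gives uniform exponential growth. The cocycle is then uniformly hyperbolic, and $\lambda$ is not in the spectrum.

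For the last assertion, carry out the construction of Section \ref{OPT} with $E=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ and $\phi$ the identity. Then $\cV=\R E^\top$, so $E+F$ is a Schr\"odinger system at $\lambda=0$. Like the almost Mathieu cocycle from which it is built, it has a positive exponent and is not uniformly hyperbolic. $\Box$

\end{document}
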